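\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tmin}{T_{\min}}
\newcommand{\WF}{\operatorname{WF}_a}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Null controllability of analytic subelliptic\\ heat equations in the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

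\begin{document}
\maketitle

\begin{abstract}
We study the null controllability of $\partial_tf+\cL f=\mathds 1_\omega u$, where $\cL$ is a sub-Laplacian with analytic coefficients on a compact manifold, in any dimension and without any symmetry. If the characteristic set of $\cL$ is symplectic at one point above the exterior of $\omega$, a positive minimal time is needed. If it is symplectic everywhere, as on contact manifolds and for operators of Grushin type, this time is finite as soon as the connected components of the uncontrolled set are small. On every analytic contact manifold of dimension three, the minimal time for the complement of a Riemannian ball of radius $r$ is asymptotic to $r^2/4$. In dimension $2d+1$, for metrics compatible with the contact structure, it is asymptotic to $r^2/(4d)$. The proofs compare the radius of analyticity of free solutions with that of the states produced by a distant control.
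\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{The problem of controllability of subelliptic heat equations}

Let $M$ be a compact connected real-analytic manifold without boundary, with a positive analytic density. Let $\cL$ be an operator on $M$ that can be written near each point as $\sum_{j=1}^mX_j^*X_j$, where the $X_j$ are real analytic vector fields whose iterated brackets span the tangent space. Then $\cL$ is subelliptic \cite{Hor67}, and it defines a nonnegative self-adjoint operator on $L^2(M)$ with compact resolvent. We write $\cD_x$ for the span of the vectors $X_j(x)$. Given an open set $\omega\subset M$, we consider
\begin{equation}\label{eq:control}
(\partial_t+\cL)f=\mathds 1_\omega u\quad\text{on }(0,T)\times M,\qquad f(0)=f_0 .
\end{equation}

\begin{definition}
Equation \eqref{eq:control} is null-controllable on $\omega$ in time $T$ if every $f_0\in L^2(M)$ admits a control $u\in L^2((0,T)\times\omega)$ for which $f(T)=0$. The infimum of these times is the \emph{minimal time} $\Tmin(\omega)\in[0,+\infty]$.
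\end{definition}

When $\cL$ is elliptic, $\Tmin(\omega)=0$ for every nonempty $\omega$. For the Grushin operator $-\partial_x^2-x^2\partial_y^2$, the minimal time can be zero, finite and positive, or infinite, depending on $\omega$. The last possibility was discovered by Koenig \cite{Koe}. He concluded that general results might be hard to obtain in this critical case, where one bracket is needed and the cost of observation has the same order as the dissipation. Our aim is to prove such results. They rest on the following condition.

\begin{definition}
Let $p_j(x,\xi)=\langle\xi,X_j(x)\rangle$. The \emph{characteristic set} $\Sigma$ consists of the nonzero covectors at which all the $p_j$ vanish. A point of $\Sigma$ is \emph{symplectic} if the ideal generated by the $p_j$, among the germs of analytic functions at this point, has generators $q_1,\dots,q_l$ whose matrix of Poisson brackets $(\{q_i,q_j\})$ is invertible.
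\end{definition}

Near such a point, $\Sigma$ is a symplectic submanifold on which $\sum p_j^2$ vanishes exactly to second order.

\begin{ex}
\begin{itemize}
\item If the $X_j$ are linearly independent, the condition says that the matrix $\langle\xi,[X_i,X_j]\rangle$ is invertible. It holds on all of $\Sigma$ when $\cD$ is a contact distribution, or more generally a fat one.
\item If $\cD$ has constant rank two and $\dim M\geq3$, there are symplectic points above a dense subset of $M$, whatever the step.
\item For the Grushin fields $\partial_{x_i}$, $x_i\partial_{y_j}$ on $\R^{n_1}_x\times\R^{n_2}_y$, every point of $\Sigma$ is symplectic. The same is true for any family that generates the same module over the analytic functions.
\end{itemize}
\end{ex}

A single symplectic point rules out controllability in small time:

\begin{theorem}\label{th:obstruction}
If $\Sigma$ has a symplectic point $(x_0,\xi_0)$ with $x_0\notin\overline\omega$, then $\Tmin(\omega)>0$.
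\end{theorem}

Thus, for contact distributions and for all distributions of rank two in dimension at least three, small-time null controllability forces $\omega$ to be dense. In the other direction, small holes can be left uncontrolled. We measure diameters with any fixed distance that induces the topology of $M$.

\begin{theorem}\label{th:holes}
Let $M_0\subset M$ be a compact set above which every point of $\Sigma$ is symplectic, and let $T>0$. There exists $\epsilon_0>0$ with the following property. If $M\setminus\omega\subset M_0$ and all the connected components of $M\setminus\omega$ have diameter less than $\epsilon_0$, then \eqref{eq:control} is null-controllable on $\omega$ in time $T$.
\end{theorem}

On a contact manifold we may take $M_0=M$, so that $0<\Tmin(\omega)<\infty$ whenever the holes are small and one of them has an interior point. It is the diameter of the holes that matters and not their thickness: by \cite{Koe}, an arbitrarily thin horizontal band is enough to make the minimal time of the Grushin equation infinite.

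Our last result gives the sharp size of the minimal time. Suppose that $\cD$ is a contact distribution on a manifold of dimension $2d+1$, and let $g$ be the metric on $\cD$ defined by $\cL$. We call $g$ \emph{compatible} if each $\cD_x$ has a $g$-orthonormal basis that is a symplectic basis for $d\alpha$, for some local contact form $\alpha$. Every metric is compatible when $d=1$. So is the Levi metric of a strictly pseudoconvex CR manifold of any dimension.

\begin{theorem}\label{th:law}
Assume that $\cD$ is a contact distribution, that $\dim M=2d+1$, and that $g$ is compatible. Let $\cK_r$ be one of the following families of sets:
\begin{itemize}
\item the closed balls of radius $r$ around a given point, for a Riemannian metric whose restriction to $\cD$ is $g$;
\item the sets of points at sub-Riemannian distance at most $r$ from a given closed embedded analytic curve transverse to $\cD$.
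\end{itemize}
Then, as $r\to0$,
\[\Tmin(M\setminus\cK_r)=\frac{r^2}{4d}\,(1+o(1)).\]
\end{theorem}

The leading term does not depend on the curvature, the torsion, the density or the dynamics of the Reeb flow. We do not obtain the exact value of $\Tmin$ for a hole of fixed size. This and other limits of our results are discussed in Section~\ref{sec:conclusion}.

\subsection{Bibliographical comments}

Null controllability in the elliptic case goes back to \cite{LR,FI}. For the Grushin equation controlled from a vertical strip, Beauchard, Cannarsa and Guglielmi \cite{BCG} found the weak, critical and strong regimes, and the minimal time was computed in \cite{BMM,BDE}. Other control regions are studied in \cite{Koe,DK,DKR}, and some surfaces in \cite{Tam,Van}. The Heisenberg heat equation is treated in \cite{BC,BDE}, with control regions invariant under the centre. All these works use a separation of variables, at least locally.

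For general analytic sub-Laplacians, Laurent and L\'eautaud \cite{LL} proved approximate controllability, and showed that at step two the cost of approaching a trajectory is polynomial in large time. Without analyticity, unique continuation itself may fail \cite{Bah}.

The closest work is that of Boulard, Hayat and Tr\'elat \cite{BHT}, who remove the separation of variables on almost-Riemannian surfaces. They compute the exact minimal time for thin collars around analytic Grushin circles, and prove that the time is positive if such a circle is not contained in $\overline\omega$. In that two-dimensional setting their formula is more precise than our statements. They also recall the conjecture, recorded in \cite[Section~5.1]{Let}, of a small-time obstruction at step two. Theorem~\ref{th:obstruction} proves this obstruction at every analytic symplectic point, in all dimensions. As far as we know, Theorems~\ref{th:holes} and~\ref{th:law} are the first null controllability results for general contact manifolds.

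Several of our tools are classical. The construction of controls by solving the heat equation sideways is due to Jones \cite{Jon} and Littman \cite{Lit}, and the link between reachable states and holomorphic functions appears in \cite{MRR}. Carleman weights that contain a Fourier multiplier in the analytic variables were introduced by Tataru \cite{Tat}. Combining a sharp spatial weight with the dissipation is the strategy of \cite{BDE}. Our decay estimate uses the methods of Agmon \cite{Agm} and of Combes and Thomas \cite{CT}; analyticity in the angle plays a similar role in \cite{Erd,Nak}.

\subsection{Outline of the proofs and plan of the article}

We write $P=\partial_t+\cL$. By duality \cite[Theorem~2.44]{Cor}, null controllability in time $T$ is equivalent to the observability inequality
\begin{equation}\label{eq:obs}
\|f(T)\|^2\leq C\int_0^T\|f(t)\|_{L^2(\omega)}^2\,dt\qquad\text{for all }f(t)=e^{-t\cL}f_0 .
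\end{equation}
Norms without a subscript are $L^2$ norms in space. When we work in a chart, we multiply functions by the square root of the density. The measure then becomes the Lebesgue measure, and $\cL$ becomes $\sum X_j^*X_j+V$ with $V$ real and analytic.

The main result that we quote concerns the analytic wave front set $\WF$.

\begin{theorem}[Treves \cite{Tre}, M\'etivier \cite{Met}; see also \cite{Sj83}]\label{th:TM}
Let $X_0,\dots,X_m$ be real analytic vector fields and $V$ a real analytic function on an open subset of $\R^n$. Let $u$ be a distribution with $(\sum_{j\geq1}X_j^*X_j+X_0+V)u=0$. Then $\WF(u)$ is contained in the characteristic set of $X_1,\dots,X_m$ and contains none of its symplectic points.
\end{theorem}

The inclusion is microlocal elliptic regularity. The second assertion is a case of the following theorem of these authors. An analytic operator whose principal symbol is nonnegative and vanishes exactly to second order on a symplectic manifold is microlocally analytic hypoelliptic there, provided that its localized operator is injective on the Schwartz space. The localized operator is a positive harmonic oscillator plus the subprincipal symbol. Here the subprincipal symbol is purely imaginary, so injectivity holds \emph{for every} $X_0$. This allows us to take $X_0=\partial_t$.

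Theorem~\ref{th:TM} has two opposite consequences. The states created by a distant control are microlocally analytic with a radius that does not shrink with $T$, while free solutions only gain a radius of order $T$. This gives Theorem~\ref{th:obstruction}. On the other hand, free solutions are analytic, and analytic solutions can be switched off in a small hole. This gives Theorem~\ref{th:holes}. For Theorem~\ref{th:law}, we place the hole in a tube around a closed transverse curve. The distribution, though not the metric, is invariant under a torus action in this tube, and this is enough to get sharp constants.

Section~\ref{sec:proofs} starts with a toy model and proves the three theorems from three estimates. The two resolvent estimates are established in Section~\ref{sec:resolvent}, and the Carleman estimate in Section~\ref{sec:carleman}. The appendices contain two lemmas of a more standard nature.

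\section{Proof of the main theorems}\label{sec:proofs}
\subsection{The toy model}

Let $J$ be the standard complex structure of $\R^{2d}$. For $z\in\R^{2d}$ and $s\in\R/L\Z$, set
\[Y_j=\partial_{z_j}+\tfrac12(Jz)_j\,\partial_s,\qquad \Xi_j=-iY_j .\]
With $D_z=-i\nabla_z$, $D_s=-i\partial_s$ and $D_\vartheta=Jz\cdot D_z$, the Heisenberg sub-Laplacian is
\begin{equation}\label{eq:model}
\Xi^2=D_z^2+D_\vartheta D_s+\tfrac14|z|^2D_s^2 .
\end{equation}
The $\Xi_j$ come in $d$ pairs with commutator $\pm iD_s$. Hence, for $v$ compactly supported in $z$,
\begin{equation}\label{eq:landau}
\|\Xi v\|^2\geq d\,\langle|D_s|v,v\rangle .
\end{equation}

For $k>0$ in $\frac{2\pi}L\Z$, the function $e^{-dkt}e^{iks-k|z|^2/4}$ solves the heat equation. Its size is $e^{-dkT}$ at time $T$, and $e^{-kr^2/4}$ outside the tube $|z|<r$. So observability from the exterior of the tube requires $dT\geq r^2/4$. A factor $e^{-\sigma k}$ at frequency $k$ corresponds to holomorphy in the strip $|\im s|<\sigma$. The condition therefore compares two radii of analyticity, $dT$ and $r^2/4$. For a general operator the frequencies are coupled and there is no explicit solution, but this comparison survives.

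\subsection{The obstruction in small time}

For $\tau\in\R$, let $G_\tau=(\cL+1+i\tau)^{-1}$, so that $\|G_\tau\|\leq1$. The next lemma replaces the explicit solutions of the toy model.

\begin{lemma}\label{lem:criterion}
Let $E,\rho>0$ and $K>1$. Suppose that for all large $k$ there is $w_k\in C^\infty(M)$ such that
\[\|w_k\|=1,\qquad\langle\cL w_k,w_k\rangle\leq Ek,\qquad\sup_{|\tau|\leq Kk}\|G_\tau w_k\|_{L^2(\omega)}\leq e^{-\rho k}.\]
Then
\[\Tmin(\omega)\geq\frac\rho E\Big(1-\frac{\log(1+E)}{\log K}\Big).\]
\end{lemma}

\begin{proof}
Let $N=\lceil\rho k/\log K\rceil$ and $f(t)=e^{-t\cL}(1+\cL/k)^{-N}w_k$. By the residue theorem and the spectral theorem,
\[f(t)=\frac1{2\pi}\int_\R e^{(1+i\tau)t}\Big(1-\frac{1+i\tau}k\Big)^{-N}G_\tau w_k\,d\tau .\]
The middle factor is bounded uniformly in $k$, and its modulus is at most $(|\tau|/k)^{-N}$. Splitting the integral at $|\tau|=Kk$, we get for $0\leq t\leq T$
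\[\|f(t)\|_{L^2(\omega)}\leq Ck\,(e^{-\rho k}+K^{-N})\leq2Cke^{-\rho k}.\]
The function $\lambda\mapsto e^{-T\lambda}(1+\lambda/k)^{-N}$ is convex and decreasing on $[0,\infty)$. Jensen's inequality for the spectral measure of $w_k$ gives
\[\|f(T)\|\geq\langle f(T),w_k\rangle\geq e^{-TEk}(1+E)^{-N}.\]
If \eqref{eq:obs} holds, letting $k\to\infty$ yields $TE+\rho\log(1+E)/\log K\geq\rho$.
\end{proof}

Let $(x_0,\xi_0)$ be a symplectic point. Choose analytic coordinates $x=(x',x'')$ centred at $x_0$ such that $\cD_{x_0}=\{dx''=0\}$, so that $\xi_0=(0,\xi_0'')$. Define
\[\cC_\ell=\{|x'|<\ell,\ |x''|<\ell^2\},\qquad
\phi_{k,\ell}=\mathds 1_{\cC_\ell}\exp\Big(ik\,\xi_0\cdot x-\frac{k|x'|^2}4-\frac{k|x''|^2}{\ell^2}\Big).\]
We prove the following estimate in Section~\ref{sec:far}.

\begin{prop}\label{prop:far}
There is $\ell_0>0$, and for every $K>0$ there is $c>0$, such that for $0<\ell\leq\ell_0$, $k\geq\ell^{-2}$ and $|\tau|\leq Kk$,
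\[\|G_\tau\phi_{k,\ell}\|_{L^2(M\setminus\cC_\ell)}\leq C_{K,\ell}\,e^{-c\ell^2k}.\]
\end{prop}

That $c$ does not depend on $\ell$ will be needed only for Theorem~\ref{th:law}.

\begin{proof}[Proof of Theorem~\ref{th:obstruction}]
Fix $\ell\leq\ell_0$ such that $\cC_\ell\cap\omega=\emptyset$, and $\chi\in C_c^\infty(\cC_\ell)$ equal to $1$ on $\cC_{\ell/2}$. Let $w_k=\chi\phi_{k,\ell}/\|\chi\phi_{k,\ell}\|$. The denominator is bounded below by a negative power of $k$, and $(1-\chi)\phi_{k,\ell}=O(e^{-\ell^2k/16})$.

Since $\xi_0$ annihilates the vectors $X_j(x_0)$, we have $|X_j\phi_{k,\ell}|\leq Ck|x||\phi_{k,\ell}|$ in $\cC_\ell$. Hence $\langle\cL w_k,w_k\rangle\leq Ek$ for some $E$ and all large $k$. Take $K=(1+E)^2$. By Proposition~\ref{prop:far}, the hypotheses of Lemma~\ref{lem:criterion} hold for some $\rho>0$. Therefore $\Tmin(\omega)\geq\rho/(2E)$.
\end{proof}

\subsection{Controls for small holes}

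The next lemma, proved in Appendix~\ref{app:CK}, solves the heat equation near a point without enlarging the support in time.

\begin{lemma}\label{lem:CK}
Let $x_0\in M$, and let $\Delta$ be a complex polydisc centred at $x_0$ in an analytic chart. There is a neighbourhood $U\subset M$ of $x_0$ with the following property. Let $h(t,x)$ be smooth on $\R\times\Delta$ and holomorphic in $x$, with $|\partial_t^nh|\leq C^{n+1}n!^{3/2}$ for some $C$ and all $n$. Assume that $h=0$ for $t$ outside a segment $I$. Then there is $v\in C^\infty(\R\times U)$ such that $Pv=h$, and $v=0$ for $t\notin I$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:holes}]
Let $I=[T/4,3T/4]$ and $F(t)=e^{-t\cL}f_0$.

\paragraph{Free solutions are analytic.}
Let $x_0\in M_0$. Being symplectic is an open and conic condition on $\Sigma$. So there is a closed coordinate ball $B$ centred at $x_0$ such that $\Sigma$ is symplectic above a neighbourhood of $B$.

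The function $F$ is holomorphic in $t=t_1+it_2$ for $t_1>0$. As a distribution in $(t_1,t_2,x)$, it satisfies
\[(\partial_{t_1}+i\partial_{t_2})F=0,\qquad(\partial_{t_1}+\cL)F=0.\]
By the first equation, the variables dual to $t_1$ and $t_2$ vanish on $\WF(F)$, so $\xi\neq0$ there. By the second equation and Theorem~\ref{th:TM}, $\WF(F)$ is then empty above a neighbourhood of $I\times B$. Thus, for each $f_0$, there is an integer $C$ such that
\begin{equation}\label{eq:analytic}
|\partial_t^n\partial_x^\alpha F|\leq C^{1+n+|\alpha|}\,n!\,\alpha!\quad\text{on }I\times B,\text{ for all }n,\alpha .
\end{equation}

By subellipticity, each derivative of $F$ at a point of $I\times B$ is a continuous linear function of $f_0\in L^2(M)$. So the data satisfying \eqref{eq:analytic} with a given $C$ form a closed, convex and symmetric set. By Baire's theorem, one of these sets contains a ball around $0$. Consequently there is a polydisc $\Delta$ centred at $x_0$, \emph{independent of $f_0$}, to which $F(t)$ extends holomorphically for $t\in I$, with $|\partial_t^nF|\leq C^{n+1}n!$ on $I\times\Delta$ for some $C$.

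\paragraph{Construction of the control.}
Let $\theta(t)$ be a function of Gevrey class $3/2$, equal to $1$ for $t\leq T/4$ and to $0$ for $t\geq3T/4$. We apply Lemma~\ref{lem:CK} to $h=\theta'F$. We obtain a neighbourhood $U_{x_0}$, independent of $f_0$, and a smooth solution $v_{x_0}$ of $Pv_{x_0}=\theta'F$ on $\R\times U_{x_0}$ that vanishes for $t\notin I$. Let $\epsilon_0$ be a Lebesgue number of the covering $(U_x)_{x\in M_0}$ of $M_0$.

Let $\cK=M\setminus\omega$ be as in the theorem. Each component of $\cK$ lies in some $U_x$. Since $\cK$ is compact, this component lies in a subset of $\cK\cap U_x$ that is open and closed in $\cK$. Hence $\cK$ is a finite disjoint union of compact sets $\cK_i\subset U_{x_i}$. Choose $\chi_i\in C_c^\infty(U_{x_i})$ with disjoint supports and equal to $1$ near $\cK_i$. Set
\[f=\theta F-\sum_i\chi_iv_{x_i}.\]
Then $f(0)=f_0$ and $f(T)=0$. The function $u=Pf$ is smooth and vanishes near $\cK$, so it is the required control.
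\end{proof}

\subsection{The case of contact manifolds}\label{sec:contact}

We now assume the hypotheses of Theorem~\ref{th:law}. The following normal form is proved in Appendix~\ref{app:tube}.

\begin{lemma}\label{lem:tube}
Let $\gamma$ be a closed embedded analytic curve transverse to $\cD$. Near $\gamma$ there are analytic coordinates $(z,s)$, with $z\in\R^{2d}$ small and $s\in\R/L\Z$, such that $\gamma=\{z=0\}$ and the fields $Y_j$ form a basis of $\cD$ that is orthonormal along $\gamma$. Moreover, every tangent line transverse to $\cD$ is tangent to such a curve.
\end{lemma}

In these coordinates, with our convention on the density,
\begin{equation}\label{eq:normal}
\cL=\sum_{i,j}\Xi_i\,a_{ij}(z,s)\,\Xi_j+V(z,s),\qquad a(0,s)=\mathrm{Id},
\end{equation}
where $a$ is real, symmetric and analytic. The functions $a$ and $V$ extend holomorphically to a fixed complex neighbourhood of $\gamma$. We write $\cT_r=\{|z|<r\}$.

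\begin{prop}\label{prop:law}
For every $\epsilon>0$ there are $A,r_0>0$ such that, for $0<r\leq r_0$:
\begin{itemize}
\item[(i)] if $\omega$ does not meet $\{|z|<r,\ |s|<Ar^2\}$, then $\Tmin(\omega)\geq(1-\epsilon)r^2/(4d)$;
\item[(ii)] if $M\setminus\omega\subset\cT_r$, then $\Tmin(\omega)\leq(1+\epsilon)r^2/(4d)$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:law}]
For a ball centred at $x_0$, choose $\gamma$ through $x_0=(0,0)$ and orthogonal to $\cD_{x_0}$. The Riemannian metric at $x_0$ is then $|dz|^2+c\,ds^2$ for some $c>0$. It follows that
\[\{|z|<(1-o(1))r,\ |s|<r^{3/2}\}\subset\cK_r\subset\cT_{(1+o(1))r}.\]
These inclusions also hold for the neighbourhoods of $\gamma$. Indeed, the radial segments with constant $s$ are horizontal, and a horizontal curve in $\cT_{2r}$ has the same length as its projection on the $z$ space, up to a factor $1+O(r)$. Proposition~\ref{prop:law} applies to both families.
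\end{proof}

\paragraph{The lower bound.}
Let $0<\delta<1/10$, $A\geq4\delta^{-2}$ and $\ell^2=Ar^2$. Let $\chi(z)$ be a radial cut-off function supported in $|z|<r$ and equal to $1$ for $|z|\leq(1-\delta)r$. Define
\begin{equation}\label{eq:packet}
w_k=\chi(z)\,e^{-k|z|^2/4}\sum_{n\in\Z}\exp\Big(ik(s+nL)-\frac{k(s+nL)^2}{\ell^2}\Big).
\end{equation}
The next estimate is proved in Section~\ref{sec:agmon}.

\begin{prop}\label{prop:agmon}
If $r$ is small enough, depending on $\delta$ and $A$, there is $C$ such that for all $k\geq1$ and $\tau\in\R$,
\[\|G_\tau w_k\|_{L^2(M\setminus\cT_r)}\leq Ck\,e^{-(1-6\delta)kr^2/4}.\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:law} (i)]
Given $\delta$, let $E=d+\delta$ and choose $K>1$ with $\log(1+E)\leq\delta\log K$. Let $c$ be given by Proposition~\ref{prop:far}, with $x'=z$, $x''=s$ and $\xi_0=ds$. Take $A=\max(4\delta^{-2},1/c)$, and then $r$ small.

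We have $w_k-\phi_{k,\ell}=O(e^{-(1-2\delta)kr^2/4})$ and $c\ell^2\geq r^2$. Moreover $\omega$ is contained in $(M\setminus\cT_r)\cup(M\setminus\cC_\ell)$. Propositions~\ref{prop:far} and~\ref{prop:agmon} therefore give, for large $k$,
\[\sup_{|\tau|\leq Kk}\|G_\tau w_k\|_{L^2(\omega)}\leq Ck\,e^{-(1-6\delta)kr^2/4}.\]
The function $\phi=\phi_{k,\ell}$ satisfies $|\Xi\phi|^2=\frac12k^2|z|^2(1+O(|s|/\ell^2))|\phi|^2$ in $\cC_\ell$. The mean of $|z|^2$ for the weight $e^{-k|z|^2/2}$ is $2d/k$. By \eqref{eq:normal}, $\langle\cL w_k,w_k\rangle=(d+o(1))k\|w_k\|^2$ as $k\to\infty$. Finally, $\|w_k\|$ is bounded below by a negative power of $k$.

Thus Lemma~\ref{lem:criterion} applies to $w_k/\|w_k\|$ with $\rho=(1-7\delta)r^2/4$, and
\[\Tmin(\omega)\geq\frac{(1-7\delta)(1-\delta)}{4(d+\delta)}\,r^2 .\]
It remains to take $\delta$ small.
\end{proof}

\paragraph{The upper bound.}
For $\beta>1/4$, $\lambda\geq1$ and $0<t<T_1\leq1$, set
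\begin{equation}\label{eq:weight}
\begin{gathered}
\psi(z)=\beta(|z|^2-r^2),\qquad\eta(t)=\frac\lambda{t^2(T_1-t)^2},\\
\Lambda=(D_s^2+\eta(t)^2)^{1/2},\qquad W=e^{\psi(z)\Lambda}.
\end{gathered}
\end{equation}
We prove the following Carleman estimate in Section~\ref{sec:carleman}.

\begin{prop}\label{prop:carleman}
Let $\beta>1/4$. There are $r_0$, $\lambda$ and $C$ such that, for $r\leq r_0$, $T_1\leq1$ and every $u\in C_c^\infty([0,T_1]\times\cT_r)$,
\[\int_0^{T_1}\|Wu\|^2dt\leq C\int_0^{T_1}\|WPu\|^2dt .\]
\end{prop}

No condition is imposed on $u$ at $t=0$ or $t=T_1$.

\begin{proof}[Proof of Proposition~\ref{prop:law} (ii)]
Let $\beta>1/4$, $0<d'<d$, $T_1\leq1$ and $T=T_1+\beta r^2/d'$. We show that \eqref{eq:obs} holds when $r$ is small, depending only on $\beta$ and $d'$. Letting $T_1\to0$ then gives $\Tmin(\omega)\leq\beta r^2/d'$, which is enough. By density, we may assume that $f_0$ is a finite sum of eigenfunctions. We denote by $\mathcal O$ the integral on the right of \eqref{eq:obs}.

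Choose $\chi\in C_c^\infty(\cT_r)$ equal to $1$ near $M\setminus\omega$. Set $u=\chi f$ and $h=Pu=[\cL,\chi]f$. Let $\tilde\chi\in C_c^\infty(\omega)$ be equal to $1$ near the support of $1-\chi$. Multiplying $Pf=0$ by $t\tilde\chi^2\bar f$ and integrating, we get
\begin{equation}\label{eq:caccioppoli}
\sup_{t\leq T}t\,\|(1-\chi)f(t)\|^2+\int_0^Tt\,\|h(t)\|^2dt\leq C\mathcal O .
\end{equation}
On the support of $\chi$, the function $\psi$ is bounded above by a negative constant, so $\|Wh\|^2\leq Ct\|h\|^2$. Also $W\geq e^{-\beta r^2(|D_s|+\eta)}$. By Proposition~\ref{prop:carleman}, there is $t_0\in[T_1/3,2T_1/3]$ such that
\begin{equation}\label{eq:weak}
\|e^{-\beta r^2|D_s|}u(t_0)\|^2\leq C\mathcal O .
\end{equation}

We now use the dissipation to remove the weight. Let $\sigma(t)=\beta r^2-d'(t-t_0)$, which vanishes at some time $t_1\leq T$. Let $v=e^{-\sigma(t)|D_s|}u$ for $t_0\leq t\leq t_1$. The Fourier coefficients in $s$ of $a-\mathrm{Id}$ are $O(|z|e^{-\sigma_0|n|})$ for some $\sigma_0>0$, and conjugation by $e^{-\sigma|D_s|}$ turns $e^{ins}$ into an operator of norm at most $e^{\sigma|n|}$. So for small $r$, the conjugate of $a$ is $\mathrm{Id}+O(r)$ in operator norm, and the conjugate of $V$ is bounded. Since $D_s$ commutes with $\Xi$,
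\[\frac12\frac d{dt}\|v\|^2\leq d'\langle|D_s|v,v\rangle-(1-Cr)\|\Xi v\|^2+C\|v\|^2+\|h\|^2 .\]
By \eqref{eq:landau}, the sum of the first two terms is nonpositive for small $r$. Gronwall's lemma, \eqref{eq:caccioppoli} and \eqref{eq:weak} give $\|u(t_1)\|^2\leq C\mathcal O$. Using \eqref{eq:caccioppoli} once more, we obtain $\|f(T)\|^2\leq\|f(t_1)\|^2\leq C\mathcal O$.
\end{proof}

\section{Estimates for the resolvent}\label{sec:resolvent}
\subsection{Decay outside a box}\label{sec:far}

We use the Bros--Iagolnitzer description of the analytic wave front set \cite[Section~6]{Sj82}. Let $u$ be a compactly supported distribution and $Q$ a positive definite quadratic form. If $(y_0,\zeta_0)\notin\WF(u)$, there are $C,c>0$ such that
\[\big|\big\langle u,\ y\mapsto e^{-\nu(i\zeta\cdot y+Q(y-y_1))}\big\rangle\big|\leq Ce^{-c\nu}\]
for all $\nu\geq1$ and all $(y_1,\zeta)$ near $(y_0,\zeta_0)$.

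\begin{proof}[Proof of Proposition~\ref{prop:far}]
The idea is to treat both the time and the scale as additional variables.

\paragraph{Rescaling.}
Let $\delta_\epsilon(y)=(\epsilon y',\epsilon^2y'')$. Write $X_j=a_j\cdot\partial_{x'}+b_j\cdot\partial_{x''}$. Since $b_j(0)=0$, the fields
\[X_j^\epsilon=a_j(\delta_\epsilon y)\cdot\partial_{y'}+\epsilon^{-1}b_j(\delta_\epsilon y)\cdot\partial_{y''}\]
are analytic in $(\epsilon,y)\in(-2\ell_0,2\ell_0)\times\cC_1$ for some $\ell_0>0$, including at $\epsilon=0$. The operator $\cL^\epsilon=\sum(X_j^\epsilon)^*X_j^\epsilon+\epsilon^2V(\delta_\epsilon y)$ satisfies $\cL^\epsilon(U\circ\delta_\epsilon)=\epsilon^2(\cL U)\circ\delta_\epsilon$.

For a germ $q$ in the ideal generated by the $p_j$ at $(0,\xi_0)$, put
\[q^\epsilon(y,\xi)=\epsilon^{-1}q(\delta_\epsilon y,\epsilon\xi',\xi'').\]
This function is analytic in $(\epsilon,y,\xi)$, because $q$ vanishes when $x=0$ and $\xi'=0$. The symbol of $X_j^\epsilon$ is $p_j^\epsilon$. If $q_1,\dots,q_l$ generate the ideal of the $p_j$, then the $q_i^\epsilon$ generate the ideal of the $p_j^\epsilon$, and
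\[\{q_i^\epsilon,q_j^\epsilon\}(y,\xi)=\{q_i,q_j\}(\delta_\epsilon y,\epsilon\xi',\xi'').\]

We now regard the $X_j^\epsilon$ as vector fields on $\Omega=(-1,1)_t\times(-2\ell_0,2\ell_0)_\epsilon\times\cC_1$. The $q_i^\epsilon$ do not depend on the variables dual to $t$ and $\epsilon$, so their brackets are unchanged. Hence all the covectors
\begin{equation}\label{eq:covectors}
(t,\epsilon,y)=(0,\ell,0),\qquad(t^*,\epsilon^*,y^*)=(\sigma,0,\xi_0),\qquad|\ell|\leq\ell_0,\quad|\sigma|\leq K,
\end{equation}
are symplectic points for these fields. They form a compact set.

\paragraph{A uniform estimate.}
Let $\mathcal N$ be the Banach space of finite complex measures $u$ on $\Omega$ such that $(\partial_t+\cL^\epsilon+\epsilon^2)u=0$, with the total variation norm. Define
\[\mathcal Fu(\nu,\ell,\sigma)=\int_\Omega e^{-\nu\left(i\sigma t+i\xi_0\cdot y+t^2+(\epsilon-\ell)^2+|y'|^2/4+|y''|^2\right)}\,du .\]
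By Theorem~\ref{th:TM}, $\WF(u)$ contains none of the covectors \eqref{eq:covectors}. So each $u\in\mathcal N$ satisfies, for some integer $n$,
\[|\mathcal Fu(\nu,\ell,\sigma)|\leq ne^{-\nu/n}\qquad(\nu\geq1,\ |\ell|\leq\ell_0,\ |\sigma|\leq K).\]
For fixed $n$, this condition defines a closed, convex and symmetric subset of $\mathcal N$. By Baire's theorem there are $C,c>0$, depending on $K$, such that in the same range of parameters
\begin{equation}\label{eq:FBI}
|\mathcal Fu(\nu,\ell,\sigma)|\leq Ce^{-2c\nu}\|u\|_{\mathcal N}\qquad\text{for all }u\in\mathcal N .
\end{equation}

\paragraph{Duality.}
Let $h\in L^2(M)$ vanish on $\cC_\ell$, and let $U=G_\tau^*h$. Then $\|U\|\leq\|h\|$, and $(\cL+1-i\tau)U=0$ in $\cC_\ell$. The measure
\[u=e^{-i\ell^2\tau t}\,U(\delta_\ell y)\,dt\,dy\otimes(\text{Dirac mass at }\epsilon=\ell)\]
belongs to $\mathcal N$, with norm at most $C_\ell\|h\|$. For $\nu=k\ell^2$ and $\sigma=-\tau/k$,
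\[\mathcal Fu(\nu,\ell,\sigma)=(\det\delta_\ell)^{-1}\,\langle U,\phi_{k,\ell}\rangle\int_{-1}^1e^{-\nu t^2}dt .\]
The last integral is at least a constant times $\nu^{-1/2}$. By \eqref{eq:FBI},
\[|\langle h,G_\tau\phi_{k,\ell}\rangle|=|\langle U,\phi_{k,\ell}\rangle|\leq C_{K,\ell}\,e^{-c\ell^2k}\|h\|.\qedhere\]
\end{proof}

\subsection{Agmon estimate in a tube}\label{sec:agmon}

\begin{proof}[Proof of Proposition~\ref{prop:agmon}]
Let $\mathcal H$ be the completion of $C_c^\infty(\cT_r)$ for the norm $\|\Xi v\|$. Since $z\cdot Y=z\cdot\nabla_z$, an integration by parts gives
\begin{equation}\label{eq:poincare}
\|v\|\leq r\|\Xi v\|\qquad(v\in\mathcal H).
\end{equation}
Let $f\in\mathcal H$ solve the Dirichlet problem $(\cL+1+i\tau)f=w_k$ in $\cT_r$. All constants below are independent of $k$ and $\tau$.

\paragraph{Localization in frequency.}
Let $U_{\theta,\sigma}=e^{i\theta D_\vartheta+i\sigma D_s}$, that is, $U_{\theta,\sigma}v(z,s)=v(e^{\theta J}z,s+\sigma)$. For real $\theta$ and $\sigma$, this unitary operator preserves $\mathcal H$. It conjugates $\cL$ to the operator $\cL^{\theta,\sigma}$ of the form \eqref{eq:normal} with coefficients
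\[a^{\theta,\sigma}=e^{-\theta J}a(e^{\theta J}z,s+\sigma)e^{\theta J},\qquad V^{\theta,\sigma}=V(e^{\theta J}z,s+\sigma).\]
Let $\Theta=\delta^{-3}$. For small $r$, these coefficients extend holomorphically to $|\im\theta|<2\Theta$, $|\im\sigma|<\ell^2$. In this region $a^{\theta,\sigma}=\mathrm{Id}+O(r)$ and $V^{\theta,\sigma}=O(1)$. By \eqref{eq:poincare}, the real part of the form of $\cL^{\theta,\sigma}$ is at least $\frac12\|\Xi v\|^2$. By the Lax--Milgram theorem, $(\cL^{\theta,\sigma}+1+i\tau)^{-1}$ exists, has norm at most $1$ on $L^2$, and is holomorphic in $(\theta,\sigma)$.

For real parameters we have
\[U_{\theta,\sigma}f=(\cL^{\theta,\sigma}+1+i\tau)^{-1}U_{\theta,\sigma}w_k .\]
The right-hand side is holomorphic. Projecting on the joint eigenspaces of $D_\vartheta$ and $D_s$, we see that the identity persists for imaginary parameters. Since $D_\vartheta w_k=0$, formula \eqref{eq:packet} gives, for real $|\sigma|<\ell^2$,
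\[\|e^{\pm\Theta D_\vartheta}f\|\leq C,\qquad\|e^{\sigma(D_s-k)}f\|\leq\|e^{\sigma(D_s-k)}w_k\|\leq Ce^{k\sigma^2/\ell^2}.\]
Let $\Pi$ be the spectral projector on $\{|D_\vartheta|\leq\delta^3kr^2,\ |D_s-k|\leq\delta k\}$. Taking $\sigma=\pm\delta\ell^2/2$ and recalling that $\delta^2\ell^2\geq4r^2$, we obtain
\begin{equation}\label{eq:sector}
\|(1-\Pi)f\|\leq Ce^{-kr^2}.
\end{equation}

\paragraph{Radial decay.}
Let $\varphi=\frac14(1-4\delta)k\,(|z|^2-\delta^2r^2)_+$ and $v=e^\varphi f$. We multiply the equation by $e^{2\varphi}\bar f$, integrate and take the real part:
\begin{equation}\label{eq:agmon}
\langle a\,\Xi v,\Xi v\rangle-\langle a\,(\nabla\varphi)v,(\nabla\varphi)v\rangle+\langle(V+1)v,v\rangle=\re\langle e^\varphi w_k,v\rangle .
\end{equation}
Note that $\|e^\varphi w_k\|\leq C$. Taking the component of $\Xi v$ along $Jz$, we have pointwise
\[|\Xi v|\geq\big|\big(|z|^{-1}D_\vartheta+\tfrac12|z|D_s\big)v\big| .\]
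On the range of $\Pi$ and for $|z|\geq\delta r$, the multiplier in parentheses is at least $\frac12(1-3\delta)k|z|$. On the other hand, $|\nabla\varphi|$ equals $\frac12(1-4\delta)k|z|$ for $|z|>\delta r$ and vanishes for $|z|<\delta r$. As $\Pi$ commutes with functions of $|z|$, it follows that
\[\||\nabla\varphi|\,\Pi v\|\leq(1-\delta)\|\Xi v\|.\]
By \eqref{eq:sector} and $\varphi\leq kr^2/4$, the norm $\||\nabla\varphi|(1-\Pi)v\|$ is bounded. Thus
\[\||\nabla\varphi|v\|^2\leq(1-\delta)^2\|\Xi v\|^2+C .\]
We insert this in \eqref{eq:agmon} and use $a=\mathrm{Id}+O(r)$ and \eqref{eq:poincare}. For small $r$ we get $\|\Xi v\|+\|v\|\leq C$.

\paragraph{Conclusion.}
For $|z|\geq(1-\delta)r$ we have $\varphi\geq(1-6\delta)kr^2/4$. Hence $f$, $\Xi f$ and $w_k$ are $O(ke^{-(1-6\delta)kr^2/4})$ in $L^2$ on this region. With the cut-off $\chi$ of \eqref{eq:packet},
\[G_\tau w_k-\chi f=G_\tau\big((1-\chi)w_k-[\cL,\chi]f\big).\]
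The right-hand side satisfies the same bound in $L^2(M)$, and $\chi f$ vanishes outside $\cT_r$.
\end{proof}

\section{The Carleman estimate}\label{sec:carleman}

We keep the notation \eqref{eq:weight} and fix $\beta>1/4$. In this section $|z|\leq r$, and the constants do not depend on $t$, $T_1$, $\lambda$ or small $r$. We have $\Lambda\geq\eta\geq\lambda$, and $\kappa=\dot\eta/\eta$ satisfies
\begin{equation}\label{eq:kappa}
\kappa^2+|\dot\kappa|\leq C\eta/\lambda .
\end{equation}

\subsection{Symbols}

\begin{definition}
We denote by $\cB$ the class of pseudodifferential operators $b(z,s,D_s,\eta)$ on $\R/L\Z$, with parameters $z$ and $\eta\geq1$, whose symbols satisfy
\[|\partial_{z,s}^\alpha\partial_{k,\eta}^{\alpha'}b(z,s,k,\eta)|\leq C_{\alpha\alpha'}(k^2+\eta^2)^{-|\alpha'|/2}.\]
\end{definition}

By the usual calculus with a large parameter, $\cB$ is an algebra of uniformly bounded operators that is stable under adjoints. If $b,b'\in\cB$ and $q\in\R$, then
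\[\Lambda^qb\Lambda^{-q},\quad[\Lambda,b],\quad[D_{z_j},b],\quad\Lambda[b,b']\quad\text{belong to }\cB,\qquad\text{and}\quad\partial_tb\in\kappa\cB .\]
The class contains $z_j$, $D_s/\Lambda$ and $\eta/\Lambda$. Analyticity is used only through the next lemma.

\begin{lemma}\label{lem:conjugation}
Let $b(z,s)$ be analytic near $\gamma$. For small $r$, there is $\tilde b\in\cB$ such that $Wb=\tilde bW$.
\end{lemma}

\begin{proof}
Write $b=\sum_nb_n(z)e^{ins}$ with $n\in\frac{2\pi}L\Z$ and $|\partial^\alpha b_n|\leq C_\alpha e^{-\sigma_0|n|}$. Let $\Lambda(k)=(k^2+\eta^2)^{1/2}$. The symbol of $\tilde b$ is
\[\sum_nb_n(z)\,e^{ins}\exp\big(\psi(z)(\Lambda(k+n)-\Lambda(k))\big).\]
The difference $\Lambda(k+n)-\Lambda(k)$ is at most $|n|$ in modulus. Its derivatives of order $j$ in $(k,\eta)$ are $O((1+|n|)^{j+1}\Lambda(k)^{-j})$. Since $|\psi|\leq\beta r^2$, the series converges in $\cB$ as soon as $\beta r^2\leq\sigma_0/2$.
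\end{proof}

Let $Z_1,\dots,Z_{4d}$ be the operators $D_{z_j}$ and $z_j\Lambda$. They commute with $\Lambda$, and
\[[Z_i,Z_j]\in\mathbb C\Lambda,\qquad[Z_j,\cB]\subset\cB .\]
Let $\cQ_p$ be the space of sums of terms $bZ_{j_1}\cdots Z_{j_q}$ with $b\in\cB$ and $q\leq p$. These spaces are stable under adjoints, and $\cQ_p\cQ_{p'}\subset\cQ_{p+p'}$. We have $\Xi_j\in\cQ_1$, $\Lambda\in\cQ_2$ and $\partial_t\cQ_p\subset\kappa\cQ_p$. The space of remainders
\[\cR=\sum_jz_j\cQ_2+\cQ_1\subset\cQ_2\]
is also stable under adjoints.

On each Fourier mode in $s$, the operator $H=\sum Z_j^2=D_z^2+\Lambda^2|z|^2$ is a harmonic oscillator on $\R^{2d}$. Hence $H\geq\Lambda$, and for $v\in C_c^\infty(\cT_r)$,
\begin{equation}\label{eq:oscillator}
\|\Lambda^qQv\|\leq C\|\Lambda^qH^{p/2}v\|\qquad(Q\in\cQ_p,\ q\in\R).
\end{equation}
We will use the two quantities
\[N_1=\|\Lambda^{1/2}H^{1/2}v\|\geq\|\Lambda v\|,\qquad N_2=\|\Lambda^{-1/2}Hv\| .\]

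\begin{lemma}\label{lem:errors}
Let $v\in C_c^\infty(\cT_r)$, $R\in\cR$, $Q\in\cQ_2$ and $b\in\cB$. Then
\begin{align}
|\langle[R,Q]v,v\rangle|&\leq CN_2(N_1+N_2),\label{eq:err1}\\
|\langle Qv,v\rangle|&\leq C\eta^{-1}N_1^2,\label{eq:err2}\\
|\langle[b\Lambda,Q]v,v\rangle|&\leq C\eta^{-1/2}N_1^2 .\label{eq:err3}
\end{align}
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be monomials of degree at most two in the $Z_j$, and let $b,b'\in\cB$. Then
\[[bS,b'S']=[b,b']S'S+bb'[S,S']+b[S,b']S'-b'[S',b]S .\]
The first term is in $\Lambda^{-1}\cQ_4$, and the last two are in $\cQ_3$. The second is in $\cQ_3$ unless $S$ and $S'$ both have degree two, in which case it is in $\Lambda\cQ_2$. For a term of degree two in $R$, the coefficient $b$ contains a factor $z_j$. Since $z_j\Lambda$ is one of the $Z_i$, the second term is again in $\cQ_3$. Thus $[R,Q]\in\Lambda^{-1}\cQ_4+\cQ_3$.

An element of $\Lambda^{-1}\cQ_4$ is a sum of products $Q'\Lambda^{-1}Q''$ with $Q',Q''\in\cQ_2$. By \eqref{eq:oscillator}, its quadratic form is at most $CN_2^2$. An element of $\cQ_3$ is a sum of products of an element of $\cQ_1$ by an element of $\cQ_2$, and its form is at most $CN_1N_2$. This proves \eqref{eq:err1}.

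In the same way, $|\langle Qv,v\rangle|\leq C\|H^{1/2}v\|^2$, which gives \eqref{eq:err2}. Finally $[b\Lambda,Q]\in\cQ_2+\Lambda\cQ_1$, and the form of an element of $\Lambda\cQ_1$ is at most $CN_1\|\Lambda^{1/2}v\|\leq C\eta^{-1/2}N_1^2$.
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Proposition~\ref{prop:carleman}]
Let $v=Wu$. On the support of $u$, the function $\psi$ is bounded above by a negative constant. So $v$ and its derivatives decay faster than any power of $1/\eta$ as $t\to0$ and $t\to T_1$.

\paragraph{The conjugated operator.}
We have $W\Xi_j=(\Xi_j+2i\beta z_j\Lambda)W$ and $W\partial_t=(\partial_t-\psi\dot\Lambda)W$. Here $-\psi\dot\Lambda=\kappa b_0\Lambda$, with $b_0=-\psi\eta^2\Lambda^{-2}\in\cB$. Write $a=\mathrm{Id}+\sum z_ja^{(j)}$ with $a^{(j)}$ analytic, and apply Lemma~\ref{lem:conjugation} to the $a^{(j)}$ and to $V$. We obtain $WPu=(\partial_t+Q_1+iQ_2)v$, where $Q_1$ and $Q_2$ are symmetric and
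\begin{align*}
Q_1&=Q_1^0+\kappa b_0\Lambda+R_1,&Q_1^0&=\Xi^2-4\beta^2\Lambda^2|z|^2,\\
Q_2&=Q_2^0+R_2,&Q_2^0&=2\beta\Lambda\,(z\cdot D_z+D_z\cdot z),
\end{align*}
with $R_1,R_2\in\cR$. Expanding the square and integrating by parts in $t$, we get
\begin{equation}\label{eq:square}
\int_0^{T_1}\|WPu\|^2dt\geq\int_0^{T_1}\Big(\|Q_1v\|^2+\big\langle(i[Q_1,Q_2]-\dot Q_1)v,v\big\rangle\Big)dt .
\end{equation}

\paragraph{The positive commutator.}
The operator $Q_2^0$ is $4\beta\Lambda$ times the generator of the dilations in $z$, which commutes with $D_\vartheta$. By \eqref{eq:model},
\[i[Q_1^0,Q_2^0]=8\beta\Lambda\Big(D_z^2+\big(4\beta^2\Lambda^2-\tfrac14D_s^2\big)|z|^2\Big)\geq c_0\Lambda H .\]
The constant $c_0$ is positive because $\beta>1/4$. This is where the sharp constant comes from.

The commutators $[R_1,Q_2]$ and $[Q_1^0,R_2]$ are estimated by \eqref{eq:err1}. The commutator $[\kappa b_0\Lambda,Q_2]$ is estimated by \eqref{eq:err3} and \eqref{eq:kappa}. Since $\dot Q_1\in\kappa\cQ_2+\kappa^2\cQ_2+\dot\kappa\cQ_2$, this last term is estimated by \eqref{eq:err2} and \eqref{eq:kappa}. Altogether,
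\begin{equation}\label{eq:commutator}
\big\langle(i[Q_1,Q_2]-\dot Q_1)v,v\big\rangle\geq(c_0-C\lambda^{-1/2})N_1^2-CN_2(N_1+N_2).
\end{equation}

\paragraph{Absorbing the errors.}
By \eqref{eq:model}, $Q_1^0-H\in\sum_jz_j\Lambda\cQ_1$. Using $|z|\leq r$, \eqref{eq:kappa} and \eqref{eq:oscillator}, we find
\begin{align*}
\|\Lambda^{-1/2}(Q_1^0-H)v\|&\leq CrN_1,\\
\|\Lambda^{-1/2}\kappa b_0\Lambda v\|&\leq C\lambda^{-1/2}N_1,\\
\|\Lambda^{-1/2}R_1v\|&\leq CrN_2+C\lambda^{-1}N_1 .
\end{align*}
Hence, for small $r$,
\[N_2\leq2\lambda^{-1/2}\|Q_1v\|+C(r+\lambda^{-1/2})N_1 .\]
We insert this in \eqref{eq:commutator}. For $r$ small and $\lambda$ large, the integrand on the right of \eqref{eq:square} is at least $\frac12c_0N_1^2\geq\frac12c_0\|v\|^2$.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

A finite and positive minimal time is not a peculiarity of the Grushin and Heisenberg models. It occurs for every analytic sub-Laplacian whose characteristic set is nonempty and symplectic, and on contact manifolds with a compatible metric it obeys a universal law for small holes. Our proofs use analyticity only near the uncontrolled set. Several questions remain.

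\begin{itemize}
\item We do not know whether Theorem~\ref{th:holes} holds for every analytic operator of step two, or at the tangency points of almost-Riemannian surfaces. Our proof needs free solutions to be analytic, and Theorem~\ref{th:TM} no longer guarantees this.
\item For large holes in a general contact manifold, we have no criterion for the finiteness of $\Tmin$.
\item For sub-Riemannian balls of radius $r$, in the setting of Theorem~\ref{th:law}, Proposition~\ref{prop:law} and the ball-box theorem give $cr^2\leq\Tmin\leq(1+o(1))r^2/(4d)$. These balls are too short in the transverse direction for our lower bound to be sharp.
\item The number $r^2/(4d)$ is the maximum of the solution of $-\Delta v=1$ that vanishes on the boundary of the ball of radius $r$ in $\R^{2d}$. The minimal time $a^2/2$ of \cite{BMM} is the same maximum for the interval $(-a,a)$. We conjecture that, in dimension three, this rule gives the leading term for thin tubes with any convex cross-section.
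\end{itemize}

\appendix
\section{Solving the heat equation sideways}\label{app:CK}

\begin{proof}[Proof of Lemma~\ref{lem:CK}]
Some $X_j$ does not vanish at $x_0$. After a linear change of coordinates, the hyperplane $\{x_1=0\}$ is non-characteristic for $\cL$ at $x_0=0$. For a holomorphic germ $b$, let $\mathcal Ib$ be the germ that solves $\cL\,\mathcal Ib=b$ with zero Cauchy data on $\{x_1=0\}$.

Let $b$ be bounded and holomorphic on $\Delta$. We add two complex variables $\sigma$ and $\zeta$, and solve
\[(\cL-\zeta\partial_\sigma^2)\Phi=\frac{b(x)}{1-\sigma},\qquad\Phi=\partial_{x_1}\Phi=0\quad\text{on }\{x_1=0\}.\]
By the linear Cauchy--Kovalevskaya theorem \cite[Section~9.4]{Hor}, $\Phi$ is holomorphic and bounded by $C\sup_\Delta|b|$ on a polydisc in $(x,\sigma,\zeta)$ that does not depend on $b$. By uniqueness, the coefficient of $\zeta^n$ in $\Phi$ is $(2n)!\,(1-\sigma)^{-2n-1}\mathcal I^{n+1}b$. Cauchy's inequality in $\zeta$ gives, on a fixed polydisc $\Delta'$,
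\[\sup_{\Delta'}|\mathcal I^{n+1}b|\leq\frac{C^{n+1}}{(2n)!}\sup_\Delta|b| .\]
Therefore the series
\[v=\sum_{n\geq0}(-1)^n\,\mathcal I^{n+1}\partial_t^nh\]
converges uniformly on $\R\times\Delta'$, and so do its time derivatives. Its sum is smooth and vanishes for $t\notin I$. The series for $(\partial_t+\cL)v$ telescopes to $h$. We take for $U$ the set of real points of $\Delta'$.
\end{proof}

\section{Coordinates near a transverse curve}\label{app:tube}

Lemma~\ref{lem:tube} is an analytic and framed version of the neighbourhood theorem for transverse curves \cite[Section~2.5]{Gei}.

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Let $\alpha_0=ds-\frac12Jz\cdot dz$. Its kernel is spanned by the $Y_j$.

The curve $\gamma$ co-orients $\cD$ in its neighbourhood. By compatibility, there is an analytic contact form $\alpha$ near $\gamma$ such that $d\alpha|_\cD$ has the same matrix as $d\alpha_0$ in suitable orthonormal bases. These bases form a principal $U(d)$-bundle over $\gamma$. It has a section because $U(d)$ is connected, and an analytic one by approximation. We parametrize $\gamma$ so that $\alpha(\dot\gamma)=1$. We then choose analytic tubular coordinates in which this section is $(\partial_{z_j})_j$. Along $\gamma$, we have $\alpha=\alpha_0$, and $d\alpha=d\alpha_0$ on $\cD$.

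After multiplying $\alpha$ by $e^{l(s)\cdot z}$ for a suitable $l$, we have $d\alpha=d\alpha_0$ on the whole tangent space along $\gamma$. Then $\alpha-\alpha_0=dq+O(|z|^2)$, where $q(z,s)$ is quadratic in $z$. Replacing $s$ by $s+q$, we may assume that $\alpha-\alpha_0=O(|z|^2)$.

The forms $\alpha_t=\alpha_0+t(\alpha-\alpha_0)$, $0\leq t\leq1$, are contact forms near $\gamma$. Define $v_t\in\ker\alpha_t$ by $\iota_{v_t}d\alpha_t=\alpha_0-\alpha$ on $\ker\alpha_t$. This vector field is analytic and $O(|z|^2)$. By Gray's argument, its flow at time $1$ maps $\ker\alpha_0$ to $\cD$. This flow is tangent to the identity along $\gamma$, so it provides the required coordinates.

For the last assertion, we apply the same construction to a short analytic arc tangent to the given line. In the resulting chart, this line is the $s$-axis at the origin. For $t\in\R/2\pi\Z$ and small $\epsilon$, let
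\[z(t)=\epsilon\big(e^{(t-\sin t)J}e_1-e_1\big),\qquad\dot s=\tfrac12Jz\cdot\dot z-m,\qquad s(0)=0,\]
where $m$ is the mean value of $\frac12Jz\cdot\dot z$. We have $m\neq0$, since $z$ runs once around a circle. The curve $(z,s)$ is closed and analytic. It is transverse because $\alpha_0(\dot z,\dot s)=-m$, and embedded because $z$ is injective. Finally $z(0)=\dot z(0)=0$, so it is tangent to the $s$-axis at the origin.
\end{proof}

\end{document}
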